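\documentclass{amsart}

\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\br}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Area and continuity of exceptional homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every planar compact set that is non-removable for quasiconformal maps is sent to a set of positive area by a homeomorphism of the plane that is conformal off the set. We also find the supremum of the areas that can be obtained. This extends the theorem of Ntalampekos on the Sierpi\'nski gasket to all non-removable sets and answers a question of Bishop. For the gasket itself we determine the optimal regularity: there is an exceptional homeomorphism with modulus of continuity $O(1/\log\log(1/t))$, and there is none with modulus $o(1/\log\log(1/t))$.
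\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main results}
This paper concerns the homeomorphisms that witness the non-removability of a planar set. We determine how much area they can give to an arbitrary compact set, and how regular they can be when the set is the Sierpi\'nski gasket.

\begin{definition}\label{def:removable}
A compact set $E\subset\C$ is \emph{conformally removable} if every homeomorphism of $\C$ that is conformal in $\C\setminus E$ has the form $az+b$. It is \emph{$W^{1,2}$-removable} if every continuous function on $\C$ that belongs to $W^{1,2}(\C\setminus E)$ belongs to $W^{1,2}(\C)$.
\end{definition}

Conformal removability is equivalent to its quasiconformal analogue, and it fails for sets of positive area; see the survey \cite{Yo}. Ntalampekos \cite[Theorem 1.8]{Nt19} proved that the Sierpi\'nski gasket $K$ is non-removable, by constructing a homeomorphism that is quasiconformal off $K$ and sends $K$ to a set of positive area. All Sierpi\'nski carpets can be blown up in this way \cite{Nt21}; related results for product sets and flexible curves appear in \cite{KW} and \cite{Ro}. The question whether this can be done for \emph{every} non-removable set goes back to Bishop \cite{Bi}.

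The qualitative theory has advanced very recently. OpenAI \cite[Theorem 5.1]{OA} announced that a totally disconnected, conformally removable compact set is $W^{1,2}$-removable. Assuming this, Ntalampekos \cite{Nt26} showed that the two notions in Definition \ref{def:removable} agree for all compact sets, which settles a problem from \cite{Bi} and \cite{JS}. He deduced that every image of $K$ under a homeomorphism of the plane is non-removable. Without using \cite{OA}, Hu and Liu \cite{HL} proved that removability of arcs is a local property, and that conformal welding is injective exactly at the removable curves. These statements say nothing about the area of the image or the regularity of the map.

Our first result shows that every non-removable set can be blown up. We write $|A|$ for the area of $A$.

\begin{theorem}\label{thm:blowup}
For a compact set $E\subset \C$ the following are equivalent.
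\begin{enumerate}[\upshape(i)]
\item $E$ is non-removable for (quasi)conformal maps.
\item $E$ is non-removable for $W^{1,2}$.
\item There exist a totally disconnected compact set $E'\subset E$ and a homeomorphism $f$ of $\C$, conformal in $\C\setminus E'$, such that $|f(E')|>0$.
\end{enumerate}
\end{theorem}

The new assertion is the positivity of the area in (iii). The proof does not rely on the results of \cite{OA}, \cite{Nt26} or \cite{HL}, so it also gives a short proof of the equivalence of (i) and (ii). Homeomorphic copies of the gasket satisfy (ii) by \cite[Theorem 1.7]{Nt19}, and we obtain:

\begin{corollary}
Let $h$ be a homeomorphism of $\C$. Then some homeomorphism of $\C$ that is conformal off $h(K)$ maps $h(K)$ to a set of positive area.
\end{corollary}

Theorem \ref{thm:blowup} has a sharp quantitative form. Let $\mathcal H(E)$ be the set of homeomorphisms $f$ of $\C$ that are conformal in $\C\setminus E$ and satisfy $f(z)=z+O(1/z)$ at $\infty$. Let
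\[
M(E)=\sup_\phi\, \Big|\lim_{z\to\infty} z\phi(z)\Big|,
\]
where $\phi$ ranges over the \emph{continuous} functions on $\C$ that are holomorphic off $E$, vanish at $\infty$, and satisfy $\int_{\C\setminus E}|\phi'|^2\le\pi$.

\begin{theorem}\label{thm:area}
For every compact set $E\subset\C$ we have
\[
\sup_{f\in\mathcal H(E)}|f(E)|=\pi M(E)^2.
\]
The same value is obtained as the supremum of $|f(E')|$ over the totally disconnected compact sets $E'\subset E$ and the maps $f\in\mathcal H(E')$.
\end{theorem}

For conformal maps of a domain, with no continuity required on its complement, the corresponding identity is classical; see Ahlfors and Beurling \cite{AB}.

We now return to the gasket, constructed in a closed equilateral triangle $V_0$ of sidelength $1$. It is removable for $W^{1,p}$ when $p>2$ \cite{Nt20}, which suggests that its exceptional homeomorphisms must be rough. The next two theorems say exactly how rough.

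\begin{theorem}\label{thm:construction}
For each $\delta>0$ there exist $C>0$ and a homeomorphism $F$ of $\C$ that is conformal in $\C\setminus K$, is the identity outside $V_0$, and satisfies $|F(K)|\ge(1-\delta)|V_0|$ and
\[
|F(z)-F(w)|\le \frac{C}{\log\log(1/|z-w|)}\qquad\text{for } 0<|z-w|\le \tfrac1{10}.
\]
\end{theorem}

\begin{theorem}\label{thm:removable}
Let $f\colon\C\to\C$ be continuous, with $f\in W^{1,2}(B\setminus K)$ for every disc $B$. Let $\omega$ be the modulus of continuity of $f|_K$. If
\[
\liminf_{t\to0}\ \omega(t)\log\log(1/t)=0,
\]
then $f\in W^{1,2}_{\mathrm{loc}}(\C)$. In particular, a homeomorphism that satisfies this condition and is (quasi)conformal off $K$ is (quasi)conformal in $\C$.
\end{theorem}

Thus the gasket is removable for H\"older continuous homeomorphisms, and even for those with modulus of continuity $(\log(1/t))^{-\alpha}$, for any $\alpha>0$.

\subsection{Sketch of the proofs}
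For Theorems \ref{thm:blowup} and \ref{thm:area} we first reduce to a totally disconnected set $E$. To a coefficient $0\le\mu<1$ supported near $E$ we attach three homeomorphisms $H$, $u$ and $f=(H+u)/2$. The map $f$ is conformal where $\mu=0$; it is a quasiconformal version of the half-sum of the two slit maps, which is the extremal map in \cite{AB}. Taking $\mu$ close to $1$ near $E$ inflates $E$, but it may destroy the continuity of $u$ in the limit. We therefore lower $\mu$ on the discs where $u$ oscillates too much. As these discs depend on $u$, they are selected by Brouwer's theorem. Their images under $H$ can be covered by squares of controlled total length, and for this reason a continuous exceptional function does not notice the change.

The use of the pair $H,f$, the selection by Brouwer's theorem, and the finite-length estimate are ideas of Hu and Liu \cite{HL}. They work on an arc, with a Dirichlet problem constrained by a given exceptional embedding. We use Beltrami coefficients instead. This allows us to start from a single Sobolev function, to treat all scales at once, and to keep track of area.

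For Theorem \ref{thm:construction} we start from the idea in \cite{Nt19} of collapsing the complementary triangles to tripods with convex regions between them. We map each triangle conformally onto a thin curvilinear tripod, so that no auxiliary surface or uniformization theorem is needed. Each time the diameters of the convex regions are halved, their areas are roughly squared, and this produces the double logarithm. The proof of Theorem \ref{thm:removable} shows that the squaring cannot be avoided.

\subsection{Organization of the paper}
Section \ref{sec:prelim} contains notation and two estimates for Sobolev homeomorphisms. Theorems \ref{thm:blowup} and \ref{thm:area} are proved in Section \ref{sec:blowup}, Theorem \ref{thm:removable} in Section \ref{sec:removable}, and Theorem \ref{thm:construction} in Section \ref{sec:construction}. These three sections are independent of each other.

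\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $a\lesssim b$ if $a\le Cb$ with an absolute constant $C$, unless another dependence is stated. The unit disc is $\D$, and plane integrals are taken with respect to area. For a compact set $E$, let $\mathcal D(E)$ be the space of continuous, compactly supported functions $v\colon\C\to\C$ that lie in $W^{1,2}(\C\setminus E)$. We denote by $\nabla_Ev$ the gradient of $v$ off $E$, extended by $0$ on $E$.

\subsection{Sobolev homeomorphisms}
For complex-valued Sobolev functions put
\[
\|Da\|=|a_z|+|a_{\bar z}|,\qquad \{a,b\}=a_zb_{\bar z}-a_{\bar z}b_z .
\]
Then $|\{a,b\}|\le\|Da\|\|Db\|$, and $J_a=\{a,\bar a\}$ is the Jacobian. By approximation,
\begin{equation}\label{eq:null}
\int\{a,b\}=0\quad\text{if $a,b\in W^{1,2}_{\mathrm{loc}}(\C)$ and $b$ has compact support.}
\end{equation}
Recall that the area formula holds for continuous planar maps in $W^{1,q}_{\mathrm{loc}}$, $q>2$.

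\begin{lemma}\label{lem:sobolev}
Let $H,u\in W^{1,q}_{\mathrm{loc}}$, $q>2$, be homeomorphisms of $\C$.
\begin{enumerate}[\upshape(a)]
\item For every disc $B(y,r)$,
\[
r\diam u\big(H^{-1}(B(y,r))\big)\le\int_{H^{-1}(B(y,2r))}\|DH\|\|Du\|.
\]
\item If $w\in W^{1,2}_{\mathrm{loc}}(\C)$ is continuous and $Q$ is an open square of side $r$, then
\[
\Big|\int_{H^{-1}(Q)}\{H,w\}\Big|\le 4r\diam w(H^{-1}(Q)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $a,b\in H^{-1}(B(y,r))$. After rotating $u$, we may assume that $u(b)-u(a)>0$. For $r<s<2r$ the Jordan curve $u(H^{-1}(\partial B(y,s)))$ surrounds $u(a)$ and $u(b)$. Hence the image of $H^{-1}(B(y,2r))$ under $(|H-y|,\re u)$ contains the rectangle $(r,2r)\times(\re u(a),\re u(b))$. Now apply the area formula.

(b) Let $c$ be a value of $w$ on $H^{-1}(Q)$, and let $\chi\in C_c^\infty(Q)$. Applying \eqref{eq:null} to $H$ and $(w-c)\,\chi\circ H$, we get
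\[
\int(\chi\circ H)\{H,w\}=-\int(w-c)(\chi_{\bar z}\circ H)J_H .
\]
By the area formula, the right side has modulus at most $\diam w(H^{-1}(Q))\int|\nabla\chi|$. Let $\chi$ increase to $1_Q$ with $\int|\nabla\chi|\to4r$.
\end{proof}

\subsection{Terminology and geometry of the gasket}
A \emph{cell} of \emph{level} $n$ is one of the $3^n$ closed triangles of sidelength $2^{-n}$ that remain after $n$ steps of the construction of $K$. We write $n(V)$ for the level of $V$. A cell $V$ is the union of its three \emph{children} and its \emph{hole} $W(V)$, which is the open triangle spanned by the midpoints of the sides of $V$. (Cells and holes correspond to the $v$-triangles and bounded $w$-triangles of \cite{Nt19}.)

Every side of a cell is a dyadic subsegment of a side of $V_0$ or of a side of a hole, and every such subsegment is a side of exactly one cell. Two disjoint cells of level $n$ are at distance at least $2^{-n-1}$.

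\section{Blowing up a non-removable set}\label{sec:blowup}

Theorems \ref{thm:blowup} and \ref{thm:area} will both follow from the next statement.

\begin{prop}\label{prop:main}
Let $E\subset\C$ be compact, $v\in\mathcal D(E)$, and $\kappa>0$. There exist a totally disconnected compact set $E'\subset E$, a map $f\in\mathcal H(E')$, and a continuous function $g$, holomorphic off $E'$ and vanishing at $\infty$, such that $f-\bar g\in W^{1,2}_{\mathrm{loc}}(\C)$ and
\begin{gather}
\int_{\C\setminus E'}|g'|^2\le|f(E')|,\label{eq:areabound}\\
\Big|\int_{\C\setminus E}\big(f'v_{\bar z}+\br{g'}\,v_z\big)\Big|\le\kappa.\label{eq:defect}
\end{gather}
\end{prop}

By scaling, we assume until the end of its proof that $E\subset\D$.

\subsection{Reduction to totally disconnected sets}
Ntalampekos proved that a set that is non-removable for $W^{1,2}$ has a totally disconnected compact subset with the same property \cite[Theorem 1.1 and Corollary 1.4]{Nt26}. We give a direct proof of the version that we need.

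\begin{lemma}\label{lem:reduction}
Let $v\in\mathcal D(E)$ and $\kappa>0$. There exist a totally disconnected compact set $E'\subset E$ and $\tilde v\in\mathcal D(E')$ such that $\tilde v=v$ outside $\D$ and $\|\nabla_{E'}\tilde v-\nabla_Ev\|_2\le\kappa$.
\end{lemma}

\begin{proof}
The union of two totally disconnected compact sets is totally disconnected, and enlarging $E'$ within $E$ does not increase the error. So we may assume that $v$ is real. Fix a real $\chi\in C_c^\infty(\D)$ that equals $1$ near $E$.

Let $\delta>0$, and let $\ell$ be one of the three functions $0,x,y$. Choose finitely many numbers at which the level sets of $v+\ell$ have area zero, and such that every subinterval of $[\min_E(v+\ell),\max_E(v+\ell)]$ of length $\delta$ contains one of them. Let $O$ be a union of short open intervals around these numbers, and let $\psi(t)$ be the length of $O\cap(-\infty,t)$. Put
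\[
G=(v+\ell)^{-1}(O),\qquad E_1=E\setminus G,\qquad v_1=v-\chi\cdot\psi(v+\ell).
\]
Near each point of $E\cap G$ the function $v_1+\ell$ is constant. Hence $v_1\in\mathcal D(E_1)$, and
\[
\nabla_{E_1}v_1-\nabla_Ev=-\chi1_G(\nabla_Ev+\nabla\ell)-\psi(v+\ell)\nabla\chi .
\]
As the intervals shrink, this tends to $0$ in $L^2$, and $v_1\to v$ uniformly. Moreover, $v+\ell$ oscillates by at most $\delta$ on each component of $E_1$.

We repeat this step with $\delta=2^{-n}$, with $\ell$ running cyclically through $0,x,y$, and with both errors at most $2^{-n}\kappa$. We obtain decreasing compact sets $E_n$ and functions $v_n\in\mathcal D(E_n)$. Let $E'=\bigcap E_n$ and $\tilde v=\lim v_n$. A compact subset of $\C\setminus E'$ misses $E_n$ for large $n$, so $\tilde v\in\mathcal D(E')$ and $\nabla_{E'}\tilde v=\lim\nabla_{E_n}v_n$ in $L^2$. On each component of $E'$ the functions $\tilde v$, $\tilde v+x$ and $\tilde v+y$ are all constant. Thus the component is a point.
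\end{proof}

\subsection{A family of homeomorphisms}
A \emph{coefficient} is a measurable function $\mu\ge0$ that vanishes outside $\D$ and has $\|\mu\|_\infty<1$. Let $\mathcal C$ and $\mathcal S$ be the Cauchy and Beurling transforms; see \cite[Chapters 4--5]{AIM} for the standard facts used here. Choose $q>2$ with $\|\mu\|_\infty\|\mathcal S\|_{L^q}<1$. For $\lambda=\pm1$, the contraction principle gives a solution $h\in L^q$ of $h=\lambda\mu(1+\br{\mathcal Sh})$. Then $p_\lambda=z+\mathcal Ch\in W^{1,q}_{\mathrm{loc}}$ solves
\begin{equation}\label{eq:beltrami}
p_{\bar z}=\lambda\mu\,\br{p_z},\qquad p(z)=z+O(1/z).
\end{equation}
We associate to $\mu$ the functions
\begin{gather*}
f=\tfrac12(p_1+p_{-1}),\qquad g=\tfrac12(p_1-p_{-1}),\qquad H=f-\bar g,\qquad u=f+\bar g,\\
e=(1-\mu^2)(|f_z|^2+|g_z|^2).
\end{gather*}

\begin{lemma}\label{lem:family}
These functions have the following properties.
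\begin{enumerate}[\upshape(P1)]
\item $f$, $H$ and $u$ are homeomorphisms of $\C$, and $|H(a)-H(b)|\le2|f(a)-f(b)|$.
\item $|f(z)-z|+|g(z)|\lesssim(1+|z|)^{-1}$, and $f,g$ are holomorphic in every open set in which $\mu=0$.
\item $\int_{B(0,R)}e\le\pi R^2$ for $R\ge1$, $\|DH\|\|Du\|\le2e$, and $\|DH\|^2\le2(1-\mu)e$.
\item The maps $H$ have a modulus of continuity that is independent of $\mu$.
\item For each $k<1$, the map $\mu\mapsto u$ is continuous on $\{\|\mu\|_\infty\le k\}$ with respect to the uniform distances.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $f_{\bar z}=\mu\br{g_z}$ and $g_{\bar z}=\mu\br{f_z}$. It follows that $p_\lambda=f+\lambda g$ solves \eqref{eq:beltrami} for \emph{every} $\lambda$ with $|\lambda|=1$. By the Sto\"ilow factorization, each $p_\lambda$ is a quasiconformal homeomorphism of $\C$. We claim that
\begin{equation}\label{eq:strict}
|g(a)-g(b)|<|f(a)-f(b)|\qquad\text{for }a\ne b.
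\end{equation}
Equality would contradict the injectivity of some $p_\lambda$. The inequality holds when $a$ and $b$ are far from the origin and from each other, and the set of pairs of distinct points is connected. This proves \eqref{eq:strict}. Hence $f,H,u$ are injective, and (P1) follows from their behavior at $\infty$.

The maps $p_{\pm1}$ are homeomorphisms and are conformal outside $\br\D$. The area theorem therefore gives (P2) and $|p_{\pm1}(B(0,R))|\le\pi R^2$. Since $e=\frac12(J_{p_1}+J_{p_{-1}})$, the first claim in (P3) follows. The other two follow from
\begin{equation}\label{eq:derivatives}
H_z=(1-\mu)f_z,\quad H_{\bar z}=-(1-\mu)\br{g_z},\quad u_z=(1+\mu)f_z,\quad u_{\bar z}=(1+\mu)\br{g_z}.
\end{equation}
By (P2) and (P3), the Dirichlet integral of $H$ over any disc of radius $1$ is bounded. As $H$ is a homeomorphism, the Courant--Lebesgue lemma gives (P4). Finally, the fixed point $h\in L^q(\D)$ depends continuously on $\mu$, and $\mathcal C$ maps $L^q(\D)$ boundedly to $L^\infty(\C)$. This gives (P5).
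\end{proof}

Let $N(r)$ denote the open $r$-neighborhood of $E$.

\begin{lemma}\label{lem:limit}
Suppose that $E$ is totally disconnected, and let $\mu_n$ be coefficients that vanish outside $N(1/n)$. Along a subsequence, $f_n$ and $g_n$ converge locally uniformly in $\C\setminus E$, and $H_n$ converges uniformly in $\C$ to an injective map.

Consequently, given $\eta>0$, the following holds for all small $r>0$: if $\mu$ vanishes outside $N(r)$, then $\diam H^{-1}(B(y,4r))\le\eta$ for every $y\in\C$.
\end{lemma}

\begin{proof}
Limits $f,g,H$ exist by (P2) and (P4). The set $\C\setminus E$ is connected, so by Hurwitz's theorem $f+\lambda g$ is injective there for all $|\lambda|=1$. The proof of \eqref{eq:strict} now shows that $H=f-\bar g$ is injective in $\C\setminus E$.

Suppose that $H(a)=H(b)$ with $a\ne b$. The arcs $H_n^{-1}([H_n(a),H_n(b)])$ subconverge in the Hausdorff sense to a continuum that contains $a,b$ and on which $H$ is constant. Since $E$ is closed and totally disconnected, this continuum has more than one point outside $E$. This is a contradiction.

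If the last statement failed, we would find coefficients $\mu_n$ as above and points with $|a_n-b_n|>\eta$ and $H_n(a_n)-H_n(b_n)\to0$. These points are bounded by (P2), so the limit $H$ would not be injective.
\end{proof}

\subsection{Choice of the coefficient}

\begin{proof}[Proof of Proposition \ref{prop:main}]
It suffices to obtain \eqref{eq:defect} with an absolute multiple of $\kappa$. Suppose first that $E$ is totally disconnected; we will take $E'=E$.

\smallskip
\textbf{Step 1: The scales.} Choose $\eta_1\ge\eta_2\ge\dots>0$ such that $N(2\eta_1)\subset\D$,
\begin{equation}\label{eq:eta}
\|\nabla_Ev\|_{L^2(N(2\eta_1))}\le\kappa,\qquad\text{and}\qquad |v(a)-v(b)|\le4^{-m}\kappa\ \text{ if }|a-b|\le\eta_m .
\end{equation}
By Lemma \ref{lem:limit} there are decreasing numbers $r_m\le\min\{\eta_m,1/m\}$, each a power of $1/2$, such that
\begin{equation}\label{eq:r}
\diam H^{-1}(B(y,4r_m))\le\eta_m\quad\text{for all $y$, if $\mu=0$ outside $N(r_m)$.}
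\end{equation}
By (P4) there is $s_m>0$ such that $\diam H(B(z,s_m))\le r_m$ for all $z$ and $\mu$. If $\mu=0$ in $B(z,s_m)$, then by (P2) the function $u-\mathrm{id}$ is harmonic there and bounded by an absolute constant. So there is $\delta_m\in(0,s_m)$ such that
\begin{equation}\label{eq:delta}
\diam u(B(z,\delta_m))<2^{-m}\quad\text{if $\mu=0$ in $B(z,s_m)$.}
\end{equation}
Cover $E$ by finitely many discs $B_\alpha=B(z_\alpha,\delta_m)$, $\alpha\in I_m$, with $z_\alpha\in E$. Put $B_\alpha^*=B(z_\alpha,s_m)$. None of these choices depends on the integer $n$ below.

\smallskip
\textbf{Step 2: The fixed point.} Fix $n$ and let $U=N(r_n)$. By smoothing $v$ near $E$, we find a continuous $w\in W^{1,2}(\C)$ that equals $v$ outside a compact subset of $U$ and satisfies $\|w-v\|_\infty\le4^{-n}\kappa$. Then choose $k\in(0,1)$ with $\sqrt{1-k}\,\|\nabla w\|_2\le\kappa$.

Let $I$ be the disjoint union of $I_1,\dots,I_n$. For $t\in[0,1]^I$ consider the coefficient
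\[
\mu_t=k\,1_U\prod_{\alpha\in I}\big(1-t_\alpha1_{B_\alpha^*}\big)
\]
and the associated map $u_t$. Define a self-map of $[0,1]^I$ by replacing $t_\alpha$, for $\alpha\in I_m$, with the point of $[0,1]$ nearest to
\[
t_\alpha+\diam u_t(B_\alpha)-2^{-m}.
\]
This map is continuous by (P5), so it has a fixed point $t$. From now on $\mu=\mu_t$, and $H,u,e$ are associated to this coefficient.

If $\diam u(B_\alpha)>2^{-m}$, then $t_\alpha=1$, which contradicts \eqref{eq:delta}. If $\diam u(B_\alpha)<2^{-m}$, then $t_\alpha=0$. Therefore, for $m\le n$ and $\alpha\in I_m$,
\begin{equation}\label{eq:fixed}
\diam u(B_\alpha)\le2^{-m},\quad\text{with equality if }t_\alpha>0.
\end{equation}

\smallskip
\textbf{Step 3: The length estimate.} Translate the dyadic grid so that all its lines have preimages of area zero under $H$. Let $\mathcal Q_m$ be the family of closed dyadic squares of side $r_m$ that meet $H(B_\alpha^*)$ for some $\alpha\in I_m$ with $t_\alpha>0$. If $y$ is the center of such a square, then $H(B^*_\alpha)\subset B(y,2r_m)$. By Lemma \ref{lem:sobolev}(a), (P3) and \eqref{eq:fixed},
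\[
2^{-m}r_m\le\int_{H^{-1}(B(y,4r_m))}e .
\]
The domain of integration contains $z_\alpha$, so it lies in $N(2\eta_1)\subset\D$ by \eqref{eq:r}. For fixed $m$ the discs $B(y,4r_m)$ have bounded overlap. Hence (P3) gives
\begin{equation}\label{eq:length}
r_m\,\#\mathcal Q_m\lesssim2^m .
\end{equation}

\smallskip
\textbf{Step 4: Testing against $v$.} Let $X$ be the preimage under $H$ of the union of all squares in $\mathcal Q_1,\dots,\mathcal Q_n$. For $Q\in\mathcal Q_m$, \eqref{eq:eta} and \eqref{eq:r} give $\diam w(H^{-1}(Q))\le3\cdot4^{-m}\kappa$. We apply Lemma \ref{lem:sobolev}(b) to the maximal squares, whose interiors are disjoint, and use \eqref{eq:length}:
\[
\Big|\int_X\{H,w\}\Big|\lesssim\sum_{m=1}^n2^m4^{-m}\kappa\le\kappa .
\]
On $U\setminus X$ we have $\mu=k$, so (P3) yields
\[
\int_{U\setminus X}|\{H,w\}|\lesssim\sqrt{1-k}\,\|\nabla w\|_2\le\kappa .
\]
Since $\int\{H,w\}=0$ and $w=v$ off $U$, the integral of $\{H,v\}$ over $\C\setminus(U\cup X)$ has modulus $\lesssim\kappa$. The same bound holds over $(U\cup X)\setminus E$, by (P3) and \eqref{eq:eta}, because $U\cup X\subset N(2\eta_1)$. Thus
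\begin{equation}\label{eq:tested}
\Big|\int_{\C\setminus E}\{H,v\}\Big|\lesssim\kappa .
\end{equation}

\smallskip
\textbf{Step 5: The limit.} We restore the index $n$ and pass to a subsequence as in Lemma \ref{lem:limit}. The maps $u_n$ converge locally uniformly in $\C\setminus E$. For each $m$, the discs $B_\alpha$, $\alpha\in I_m$, cover $E$, and each of them meets $\C\setminus E$. By \eqref{eq:fixed}, $u_n$ oscillates by at most $2^{-m}$ on each of them when $n\ge m$. It follows that $u_n$ converges locally uniformly in $\C$. So do $f_n=(u_n+H_n)/2$ and $\bar g_n=(u_n-H_n)/2$.

The limits $f,g$ are continuous and holomorphic off $E$. The map $H=f-\bar g$ is injective, hence so is $f$, by (P1). With (P2) we conclude that $f\in\mathcal H(E)$ and $g(\infty)=0$.

By (P2) and (P3), $H_n\to H$ weakly in $W^{1,2}_{\mathrm{loc}}$. Hence $H\in W^{1,2}_{\mathrm{loc}}$, and \eqref{eq:tested} holds for $H$. Off $E$ we have $\{H,v\}=f'v_{\bar z}+\br{g'}v_z$, so this is \eqref{eq:defect}.

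Fatou's lemma and (P3) give
\begin{equation}\label{eq:energy}
\int_{B(0,R)\setminus E}\big(|f'|^2+|g'|^2\big)\le\pi R^2\qquad(R\ge1).
\end{equation}
On the other hand, the Laurent expansion of $f$ shows that
\[
|f(E)|+\int_{B(0,R)\setminus E}|f'|^2=|f(B(0,R))|=\pi R^2-O(R^{-2}).
\]
Subtracting and letting $R\to\infty$, we obtain \eqref{eq:areabound}.

\smallskip
For a general compact set $E$, apply what we have proved to the pair $E',\tilde v$ from Lemma \ref{lem:reduction}. By \eqref{eq:energy} for $E'$ and $R=1$, replacing $\nabla_{E'}\tilde v$ with $\nabla_Ev$ changes the integral in \eqref{eq:defect} by $O(\kappa)$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:blowup} and \ref{thm:area}}

\begin{proof}[Proof of Theorem \ref{thm:blowup}]
If $|E|>0$, then all three statements hold. Indeed, (i) follows from the measurable Riemann mapping theorem, (ii) is \cite[Theorem 1.3]{Nt19}, and in (iii) we take the identity and a Cantor subset of positive area.

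Let $|E|=0$. Then (iii) clearly implies (i). Suppose that $E$ is $W^{1,2}$-removable. A homeomorphism that is conformal off $E$ has finite Dirichlet integral on bounded subsets of $\C\setminus E$. It therefore lies in $W^{1,2}_{\mathrm{loc}}(\C)$, and it is holomorphic by Weyl's lemma. Thus (i) implies (ii).

Assume (ii), and let $v_0\in W^{1,2}(\C\setminus E)\setminus W^{1,2}(\C)$ be real and continuous. Then $\nabla_Ev_0$ is not the distributional gradient of $v_0$, so $\int\nabla_E(\psi v_0)\ne0$ for some real $\psi\in C_c^\infty(\C)$. Apply Proposition \ref{prop:main} to $v=\psi v_0$ with $\kappa<|\int_{\C\setminus E} v_{\bar z}|$. If $|f(E')|=0$, then $g\equiv0$ by \eqref{eq:areabound}. In that case $f\in W^{1,2}_{\mathrm{loc}}$, so $f$ is holomorphic and equals the identity. This contradicts \eqref{eq:defect}, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:area}]
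Let $f\in\mathcal H(E)$ and $A=|f(E)|$. The function $\phi=(\mathcal C1_{f(E)})\circ f$ is continuous, it is holomorphic off $E$, and $z\phi(z)\to A/\pi$. Since $\mathcal S$ is an isometry of $L^2$, we have $\int_{\C\setminus E}|\phi'|^2\le A$. Normalizing $\phi$, we get $A\le\pi M(E)^2$.

Conversely, let $\phi$ be as in the definition of $M(E)$, and let $a=\lim z\phi(z)$. Fix $\chi\in C_c^\infty(\C)$ with $0\le\chi\le1$ and $\chi=1$ on $\D$. For large $R$ put $v(z)=\chi(z/R)\phi(z)$, and let $E',f,g$ be given by Proposition \ref{prop:main}. Since $f'\phi=a/z+O(z^{-2})$, the Cauchy--Pompeiu formula gives $\int_{\C\setminus E}f'v_{\bar z}=-\pi a$. Also $\|v_z\|_{L^2(\C\setminus E)}\le\sqrt\pi+O(1/R)$. By \eqref{eq:areabound} and \eqref{eq:defect},
\[
\pi|a|\le\kappa+|f(E')|^{1/2}\big(\sqrt\pi+O(1/R)\big).
\]
Taking $R$ large and $\kappa$ small, we see that the supremum of $|f(E')|$ is at least $\pi|a|^2$.
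\end{proof}

\section{Removability below the critical modulus}\label{sec:removable}

In this section we prove Theorem \ref{thm:removable}; let $f$ be as in its statement.

\subsection{A discrete energy}
For a side $e$ of a cell, let $\ell(e)$ be its length, let $f_e$ be the mean of $f$ on $e$, and put
\[
q(e)^2=\ell(e)^{-2}\int_e\int_e|f(x)-f(y)|^2\,ds(x)\,ds(y).
\]
The mean of $|f-f_e|$ on $e$ is at most $q(e)$. Hence $|f_{e'}-f_e|\le2q(e)$ if $e'$ is a half of $e$. For a cell $V$ with sides $e_1,e_2,e_3$ define
\[
q(V)=\sum_iq(e_i),\qquad \mathcal E(V)^2=\sum_{V'\subset V}q(V')^2,\qquad \Delta(V)=\max_{i,l}|f_{e_i}-f_{e_l}|,
\]
where the middle sum runs over all cells contained in $V$.

Let $\sigma$ be a side of a hole $W$. Summing over the dyadic subsegments of $\sigma$ and using the trace theorem, which is scale invariant, we get
\[
\sum_{e\subset\sigma}q(e)^2\lesssim\int_\sigma\int_\sigma\frac{|f(x)-f(y)|^2}{|x-y|^2}\,ds(x)\,ds(y)\lesssim\int_W|\nabla f|^2 .
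\]
The sides of $V_0$ are treated in the same way, with exterior triangles. Hence $\mathcal E(V_0)<\infty$.

\begin{lemma}\label{lem:poincare}
For every cell $V$ and every integer $N\ge3$,
\[
\Delta(V)\lesssim\mathcal E(V)+\omega(2^{-N})\log N .
\]
\end{lemma}

\begin{proof}
Number the sides of $V$ so that $\Delta(V)=|f_{e_1}-f_{e_2}|$ and $|f_{e_1}-f_{e_3}|\ge\Delta(V)/2$. Let $V'$ be the child at the vertex $e_1\cap e_2$, and let $V''$ be the child at $e_1\cap e_3$. Then
\begin{equation}\label{eq:children}
\Delta(V)\le\Delta(V')+2q(V),\qquad \Delta(V)\le2\Delta(V'')+4q(V).
\end{equation}
Put $X_0=V$ and $X_{i+1}=X_i'$. Say that $(a,b)$ is \emph{admissible} if $\Delta(V)\le a+b\,\mathcal E(V)$ for all cells $V$. Following the chain $X_i$ for $N$ steps and using the Cauchy--Schwarz inequality, we see that $(\omega(2^{-N}),2\sqrt N)$ is admissible.

We claim that if $(a,b)$ is admissible and $b\ge1$, then $(2a,8\sqrt b)$ is admissible. Let $L=\lceil b\rceil$. The cells $X_i''$, $0\le i<L$, have disjoint interiors, so $\mathcal E(X_i'')\le\mathcal E(V)/\sqrt L$ for one of them. For this $i$, \eqref{eq:children} gives
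\[
\Delta(V)\le4\sum_{l\le i}q(X_l)+2\Delta(X_i'')\le2a+\Big(4\sqrt L+\frac{2b}{\sqrt L}\Big)\mathcal E(V)\le2a+8\sqrt b\,\mathcal E(V).
\]
This proves the claim. Applying it $j$ times, we find that
\[
\big(2^j\omega(2^{-N}),\ 64\,(2\sqrt N)^{2^{-j}}\big)
\]
is admissible. Choose $j$ with $\log N\le2^j\le2\log N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:removable}}
The hypothesis gives $\liminf_N\omega(2^{-N})\log N=0$. By Lemma \ref{lem:poincare}, $\Delta(V)\lesssim\mathcal E(V)$ for every cell. Let $f_V$ be the mean of $f$ on one of the sides of $V$. Then
\[
\int_{\partial V}|f-f_V|\,ds\lesssim2^{-n(V)}\big(q(V)+\Delta(V)\big)\lesssim2^{-n(V)}\mathcal E(V).
\]
Let $\psi\in C_c^\infty(\C)$, let $K_n$ be the union of the cells of level $n$, and let $\nu$ be the outer normal of a cell. We integrate by parts in each of the finitely many components of $\C\setminus K_n$:
\[
-\int_{\C\setminus K_n}\nabla(\psi f)=\sum_{n(V)=n}\Big(\int_{\partial V}\psi\,(f-f_V)\,\nu\,ds+f_V\int_V\nabla\psi\Big).
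\]
The second terms add up to $O(|K_n|)$. The first terms add up to $O(2^{-n}3^{n/2}\mathcal E(V_0))$, by the Cauchy--Schwarz inequality. Both bounds tend to $0$, so $\int_{\C\setminus K}\nabla(\psi f)=0$. Since $|K|=0$, this says that $\nabla_Kf$ is the weak gradient of $f$.

A homeomorphism $f$ that is $M$-quasiconformal off $K$ satisfies $\int_{B\setminus K}\|Df\|^2\le M|f(B)|$ for every disc $B$. So the last assertion of the theorem follows from the first. \qed

\section{An exceptional homeomorphism with the critical modulus}\label{sec:construction}

Here we prove Theorem \ref{thm:construction}. In this section $\|x+iy\|=\max\{|x|,|y|\}$, and diameters are taken in this norm. Its advantage is that every triangle contains a point within half of its diameter from all three vertices.

\subsection{Building block}

\begin{lemma}\label{lem:block}
There is $\eps_*\in(0,1/16]$ such that the following holds for $0<\eps\le\eps_*$. Let $U$ be a compact convex set, and let $c_1,c_2,c_3\in\partial U$ span a triangle $T$ of area $S>0$ and diameter $D\le1$. Then there is a Jordan domain $\Omega\subset T$ with $\br\Omega\cap\partial T=\{c_1,c_2,c_3\}$ such that:
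\begin{enumerate}[\upshape(B1)]
\item $|\Omega|\le2\eps^3S$, and the three components of $\inter U\setminus\br\Omega$ are convex.
\end{enumerate}
Let $W$ be an open equilateral triangle, and let $h\colon\br W\to\br\Omega$ be a homeomorphism that is conformal in $W$ and takes the vertices of $W$ to $c_1,c_2,c_3$. Let $[p,p']$ be a side of $W$, and put $a_k=p+2^{-k}(p'-p)$. There are numbers $1>t_1>t_2>\cdots>0$ such that, for all $k\ge1$:
\begin{enumerate}[\upshape(B1)]
\setcounter{enumi}{1}
\item The barycentric coordinates of $h(a_1)$ in $T$ are at least $\eps/2$, and $\|h(a_1)-c_i\|\le(\frac12+4\eps)D$ for $i=1,2,3$.
\item $t_1\ge\frac34$, $t_{k+1}\ge\frac34t_k$, and $k\le\eps^{-9}(St_k)^{-1}$.
\item $\|h(z)-h(p)\|\le(\frac12+4\eps)t_kD$ for $z\in[p,a_k]$.
\item A subsegment of $[a_k,a_{k+1}]$ of relative length $\theta$ has an image of diameter at most $\theta\eps^2t_k^2$.
\item Let $a$ lie on the arc of $\partial U$ from $h(p)$ to $h(p')$ that avoids the third vertex of $T$. Then $a$, $h(a_k)$ and $h(a_{k+1})$ span a triangle of area at least $\eps^{20}S^2t_k^4$.
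\end{enumerate}
\end{lemma}

\begin{proof}
We put $\rho=\eps^3$ and take $\eps_*$ as small as the argument requires.

\smallskip
\textbf{Step 1: The center.} Let $o$ be the center of the smallest axis-parallel rectangle that contains $T$. Every closed half-plane with $o$ on its boundary contains a side of the rectangle, and so meets $T$. Hence $o\in T$, and clearly $\|o-c_i\|\le D/2$. Put
\[
c=(1-4\eps)o+\eps(c_1+c_2+c_3+z),
\]
where $z$ lies on a side of $T$ of diameter $D$. The barycentric coordinates of $c$ are at least $\eps$. As $z$ varies, $c$ sweeps out a segment of diameter $\eps D$, so we can arrange that
\begin{equation}\label{eq:center}
\eps D/7\le\|c-c_i\|\le(\tfrac12+2\eps)D,\qquad i=1,2,3.
\end{equation}

\smallskip
\textbf{Step 2: The domain.} The rays from $c$ through the points $c_i$ cut the plane into three sectors. In the sector between $c_i$ and $c_l$ we use the coordinates
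\[
(x,y)\mapsto c+x(c_i-c)+y(c_l-c),\qquad x,y\ge0.
\]
This map multiplies areas by at least $2\eps S$. Let $P_{il}=P_{li}$ be the convex set given by $y\ge\rho(1-x)_+^2$ and $x\ge\rho(1-y)_+^2$. We define $\Omega$ to be the complement of the three sets $P_{il}$. It is bounded by three arcs, and the arc from $c_l$ to $c_i$ is the graph of the decreasing convex function
\[
\beta(x)=\max\big\{\rho(1-x)^2,\ 1-\sqrt{x/\rho}\big\},\qquad0\le x\le1 .
\]
In each sector, $\Omega$ occupies at most the fraction $4\rho/3$ of the part of $T$ in that sector. The components in (B1) are the interiors of the convex sets $U\cap P_{il}$. This proves (B1).

The \emph{leg} $L_i$ consists of the points with $x\le1$ and $y\le\rho(1-x)^2$ in the two sectors adjacent to $c_i$. On $L_i$ we write $t=1-x$. The \emph{core} consists of the points with $x,y\le\rho$ in the three sectors. The legs cover $\br\Omega$, and after the core is removed they become disjoint and relatively open in $\br\Omega$. For $z,z'\in L_i$ we have, using \eqref{eq:center},
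\begin{equation}\label{eq:leg}
\dist(z,\partial\Omega)\lesssim\rho t^2D,\qquad |t-t'|\,\eps D/7\le\|z-z'\|+\rho(t^2+t'^2)D .
\end{equation}

\smallskip
\textbf{Step 3: Upper estimates.} We may assume that $W$ has sidelength $1$. Let $\varphi\colon\D\to W$ be a conformal map taking the cube roots of unity to the vertices, so that $\varphi'(\zeta)$ is a constant multiple of $(1-\zeta^3)^{-2/3}$. The tangent to $\partial\Omega$ turns by $\pi$ at each $c_i$. Elsewhere it turns in the negative direction, by a total of $\pi$. The Schwarz--Christoffel formula for domains of bounded boundary rotation \cite[Section 3.5]{Po} therefore gives
\[
(h\circ\varphi)'(\zeta)=\frac{A}{1-\zeta^3}\exp\int_{\partial\D}\log(1-\zeta\bar\xi)\,d\nu(\xi),
\]
with a constant $A$ and a probability measure $\nu$.

Let $R_0$ be the set of points of $\br W$ at Euclidean distance at least $1/4$ from the vertices, and let $z_0$ be the center of $W$. For $k\ge1$ let $R_k=\{z\in\br W:2^{-k-1}\le|z-p|\le2^{-k}\}$, and let $z_k\in R_k$ be the point of the bisector at $p$ with $|z_k-p|=2^{-k}$. Put $\zeta_k=\varphi^{-1}(z_k)$. For $\zeta\in\varphi^{-1}(R_k)$, the numbers $|1-\zeta^3|$ and $|1-\zeta_k^3|$ are comparable, and $|\zeta-\zeta_k|\lesssim1-|\zeta_k|$. The latter gives $|1-\zeta\bar\xi|\lesssim|1-\zeta_k\bar\xi|$ for all $\xi\in\partial\D$. Combining this with Koebe's theorem, we obtain
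\begin{equation}\label{eq:lip}
|h'|\lesssim|h'(z_k)|\lesssim2^kd_k\ \text{ on }R_k\cap W,\qquad\text{where }d_k=\dist(h(z_k),\partial\Omega).
\end{equation}
In particular, $\diam h(R_k)\lesssim d_k\lesssim\rho D$ for all $k\ge0$.

The connected set $h(R_0)$ meets all three arcs of $\partial\Omega$, whereas a leg with the core removed meets only two. So $h(R_0)$ meets the core and lies within $O(\rho D)$ of $c$. By \eqref{eq:leg}, both coordinates of each of its points are $O(\eps^2)$, hence at most $\eps$. Together with Step 1 this gives (B2).

Let $h(p)=c_i$ and $h(p')=c_l$. Write $h(a_k)=(x_k,y_k)$ and define $t_k=1-x_k$. Then $t_1\ge1-\eps$. On $h([p,a_1])$ we have $y\le\eps$, and hence $x\ge\rho/2$. On $h([p,a_k])$ we have $1-x\le t_k$ and $y\le2\eps t_k$, which gives (B4). Next we claim that
\begin{equation}\label{eq:dk}
t_{k+1}\ge\tfrac34t_k\qquad\text{and}\qquad d_k\lesssim\rho t_k^2D .
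\end{equation}
This is clear if $t_{k+1}\ge3/4$. Otherwise $h(a_{k+1})$ is a point of $L_i$ at distance $\gtrsim\eps D$ from the core, and so $h(R_k)\subset L_i$. Let $\tau$ be the maximum of $t$ on $h(R_k)$. By \eqref{eq:leg}, we have $d_k\lesssim\rho\tau^2D$, and then $t$ varies on $h(R_k)$ by $O(\eps^2\tau)\le\tau/4$. This proves \eqref{eq:dk}. Now (B5) follows from \eqref{eq:lip}.

\smallskip
\textbf{Step 4: Lower estimates.} The curves in $W$ that join $[a_k,a_{k+1}]$ to the other side at $p$ form a family of modulus $\gtrsim1$. The image of that side avoids the open sector between $c_i$ and $c_l$. Since $\min\{x_k,y_k\}\ge\rho t_k^2/2$ and $D\le1$, this image is at distance $\gtrsim\rho t_k^2\eps S$ from $h(a_k)$. By the conformal invariance of modulus and the formula for the modulus of an annulus,
\[
\diam h([a_k,a_{k+1}])\gtrsim\rho\eps St_k^2 .
\]
On this arc $|\beta'|\le1/\rho$, so its diameter is $\lesssim(t_k-t_{k+1})/\rho$. We conclude that
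\begin{equation}\label{eq:step}
t_k-t_{k+1}\ge\rho^3St_k^2 .
\end{equation}
Thus $1/t_{k+1}-1/t_k\ge\rho^3S$, and this completes the proof of (B3).

The function $\beta(x)-\rho x^2$ is convex. Hence three points of the graph of $\beta$ with abscissas $s_1<s_2<s_3$ span, in the $(x,y)$-plane, an area of at least $\frac\rho2(s_2-s_1)(s_3-s_2)(s_3-s_1)$. We apply this to $h(a_k)$, $h(a_{k+1})$ and one of $c_i,c_l$. By \eqref{eq:step} and $x_k\ge\rho/2$, the true area is in both cases at least $\eps\rho^6S^2t_k^4/4\ge\eps^{20}S^2t_k^4$.

Finally, the signed area spanned by $h(a_k)$, $h(a_{k+1})$ and a point $(x,y)$ is an affine function of $(x,y)$. With the appropriate sign, it is increasing in both variables and positive at $(1,0)$ and $(0,1)$. Its minimum on $\{x,y\ge0,\ x+y\ge1\}$ is therefore attained at one of these two points. The point $a$ of (B6) lies in this set, so (B6) follows.
\end{proof}

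\subsection{Inductive definition}\label{sec:inductive}
A \emph{corner cell} is a cell that contains a vertex of $V_0$. For $V\ne V_0$ we denote the parent of $V$ by $V^1$, and the grandparent, if there is one, by $V^2$. The \emph{apex} of $V$ is the vertex that $V$ shares with $V^1$.

If $V$ is not a corner cell, then its apex $p$ is a vertex of the hole of a unique ancestor $B=B(V)$. One side of $V$ at $p$ is the subsegment $[p,a_k]$ of a side $[p,p']$ of $W(B)$, where
\[
k=k(V)=n(V)-n(B)-1\ge1.
\]
The other side of $V$ at $p$ lies in the middle half of a side of $B$. If $k=1$, then $B=V^2$. If $k\ge2$, then $V^1$ has the same $B$, $p$ and $p'$, and $k(V^1)=k-1$.

Fix $\eps_0\le\eps_*$ and put $\eps_j=2^{-j}\eps_0$. We let $F$ be the identity on $\C\setminus\inter V_0$ and proceed by induction on the level. Suppose that $F$ maps $\partial V$ homeomorphically, preserving orientation, onto the boundary of a compact convex set $U(V)$. Let $T(V)$ be the triangle spanned by the images of the midpoints of the sides of $V$. Denote its area by $S(V)$ and its diameter by $D(V)$. The \emph{rank} of $V$ is
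\[
j(V)=\begin{cases}\lfloor n(V)/2\rfloor&\text{if $V$ is a corner cell,}\\ j(B)+1+\lfloor\log_2(1/t_k)\rfloor&\text{otherwise.}\end{cases}
\]
Here $t_k$ is the number given by Lemma \ref{lem:block} for the side $[p,p']$ of $W(B)$, on which $F$ is already defined.

We check below that $S(V)>0$. We then apply Lemma \ref{lem:block} to $U(V)$ and $T(V)$ with $\eps=\eps_{j(V)}$, and obtain a domain $\Omega(V)$. On $W(V)$ we define $F$ to be the conformal map onto $\Omega(V)$ that has the prescribed values at the vertices. By (B1), the inductive assumption holds for the three children.

Clearly $S(V_0)>0$, so let $V\ne V_0$. The vertices of $T(V)$ are the images $a,b$ of the midpoints of the two sides at the apex, and the image $m$ of the midpoint of the third side. Let $b^*$ be the image of the other endpoint of the side that corresponds to $b$. When $V$ is not a corner cell, we name the points so that $b=F(a_{k+1})$ and $b^*=F(a_k)$.

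The point $b^*$ is a vertex of $T(V^1)$. All three vertices of $T(V^1)$ lie on the same arc of the convex curve $\partial U(V^1)$ between $a$ and $b$, and hence on one side of the line through $a$ and $b$. So (B2) shows that $S(V)$ is at least $\eps_{j(V^1)}/2$ times the area spanned by $a,b,b^*$. For a corner cell these three points lie on $\partial V_0$, where $F$ is the identity. For other cells we use (B6). We obtain
\begin{equation}\label{eq:S}
S(V)\gtrsim\eps_{j(V^1)}\cdot\begin{cases}4^{-n(V)}&\text{if $V$ is a corner cell,}\\ \eps_{j(B)}^{20}\,S(B)^2\,t_k^4&\text{otherwise.}\end{cases}
\end{equation}
In particular $S(V)>0$, and the induction can be continued.

\subsection{Estimates in terms of the rank}
We first observe that
\begin{equation}\label{eq:rank}
j(V^1)\le j(V)\le j(V^2)+1\qquad\text{for }n(V)\ge2,
\end{equation}
while cells of level $0$ and $1$ have rank $0$. This is clear for corner cells, and for other cells it follows by induction from (B3). If $k=1$, then $j(V)=j(V^2)+1$. If $k=2$, then $t_2>1/2$ and $j(V)=j(V^1)$. If $k\ge3$, we use $t_{k-1}>t_k>t_{k-2}/2$.

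It follows that $j(V)\le j(V^1)+1$ and $j(V)\le n(V)/2$. We also note that, for a non-corner cell,
\begin{equation}\label{eq:t}
2^{-j(V)}\le t_k\le2^{j(B)+1-j(V)} .
\end{equation}

\begin{lemma}\label{lem:diam}
For every cell, $\diam U(V)\lesssim2^{-j(V)}$.
\end{lemma}

\begin{proof}
Write $j=j(V)$ and $n=n(V)$. Call a half of a side of $V$ \emph{short} if it lies on $\partial V_0$, or if it lies on the boundary of a hole and contains no vertex of that hole. We claim that the image of a short half has diameter at most $4^{-j}$.

On $\partial V_0$ this follows from $j\le n/2$. Any other short half lies in a segment $[a_k,a_{k+1}]$ on a side of some hole $W(B)$. Let $V^*\supset V$ be the cell with side $[p,a_k]$, and let $j^*$ and $n^*$ be its rank and level. Then $B(V^*)=B$, and $j-j^*\le(n-n^*+1)/2$ by \eqref{eq:rank}. By (B5) and \eqref{eq:t}, the diameter in question is at most
\[
2^{n^*-n}\eps_{j(B)}^2t_k^2\le2\cdot4^{j^*-j}\cdot4\eps_0^2\,4^{-j^*}\le4^{-j}.
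\]
This proves the claim.

Let $V\ne V_0$, and use the notation of Section \ref{sec:inductive}. Of the four halves of the two sides at the apex, all are short, except for $[p,a_{k+1}]$ when $V$ is not a corner cell. So $a$ and $b$ are within $4^{-j}$ of vertices of $T(V^1)$, and $a$ is within $4^{-j}$ of $F(p)$. We estimate $\|m-a\|$ and $\|m-b\|$ by (B2), and $\|a-b\|$ by (B4):
\begin{equation}\label{eq:D}
D(V)\le4^{-j}+\max\big\{(\tfrac12+4\eps_{j(V^1)})D(V^1),\ (\tfrac12+4\eps_{j(B)})\,t_kD(B)\big\}.
\end{equation}
For a corner cell the second entry is replaced by $4^{-j}$.

Define $\Lambda_0=4$ and $\Lambda_{i+1}=(1+8\eps_i)\Lambda_i+2^{-i}$.This sequence is increasing and bounded. We show by induction on the level that $2^jD(V)\le\Lambda_j$; this is clear for $V_0$. Multiply \eqref{eq:D} by $2^j$, and use \eqref{eq:t} and the inductive hypothesis.
\begin{itemize}
\item If $j(V^1)=j$, the first entry contributes at most $1+\frac34\Lambda_j\le\Lambda_j$.
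\item If $j(V^1)=j-1$, it contributes at most $2^{-j}+(1+8\eps_{j-1})\Lambda_{j-1}\le\Lambda_j$.
\item The second entry contributes at most $2^{-j}+(1+8\eps_{j(B)})\Lambda_{j(B)}\le\Lambda_j$, because $j(B)<j$. For a corner cell it contributes at most $2$.
\end{itemize}
Thus $D(V)\lesssim2^{-j}$.

Finally, $F(\partial V)$ consists of images of short halves, an arc contained in $T(V^1)$, and possibly the arc $F([p,a_{k+1}])$. The last one has diameter $\lesssim t_kD(B)\lesssim2^{-j}$ by (B4) and \eqref{eq:t}. Hence $\diam U(V)\lesssim2^{-j}$.
\end{proof}

\begin{lemma}\label{lem:level}
For every cell, $\log(n(V)+2)\lesssim2^{j(V)}$, with a constant depending on $\eps_0$.
\end{lemma}

\begin{proof}
In this proof $C$ denotes constants that depend on $\eps_0$. Put $L(V)=\log(1/S(V))\ge0$ and $j=j(V)$. By \eqref{eq:S} and \eqref{eq:t}, we have $L(V)\le C(j+1)$ for corner cells, and $L(V)\le2L(B)+C(j+1)$ for all other cells. Since $j(B)\le j-1$, the latter gives
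\[
2^{-j}L(V)\le2^{-j(B)}L(B)+C(j+1)2^{-j}.
\]
The sequence $V,B(V),B(B(V)),\dots$ has strictly decreasing ranks and ends at a corner cell. Summing along it, we get $L(V)\le C2^j$.

By (B3) and \eqref{eq:t}, it follows that $n(V)-n(B)=k+1\le\exp(C2^j)$. Summing along the same sequence, we obtain $n(V)\le j\exp(C2^j)+2j+1$.
\end{proof}

\subsection{Finishing the proof of Theorem \ref{thm:construction}}
Let $\omega(t)=1/\log\log(100/t)$ for $0<t\le1$. By Lemmas \ref{lem:diam} and \ref{lem:level},
\begin{equation}\label{eq:final}
\diam U(V)\lesssim\omega(2^{-n(V)}).
\end{equation}
In (a) and (b) below, the implicit constants depend on $\eps_0$.

(a) \emph{$F$ extends to a homeomorphism.} Let $F_n$ be a homeomorphism of $\C$ that agrees with $F$ outside the interiors of the cells of level $n$, and maps each such cell $V$ onto $U(V)$. By \eqref{eq:final}, $F_n$ converges uniformly to a continuous extension of $F$, and $F(V)\subset U(V)$ for all cells.

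Let $z\ne z'$. For large $n$, each of these points either lies outside all cells of level $n$ or belongs to $K$. If both belong to $K$, they lie in disjoint cells of level $n$. In every case the injectivity of $F_n$ gives $F(z)\ne F(z')$. As $F$ is the identity outside $V_0$, it is a homeomorphism of $\C$. It is conformal off $K$ by construction.

(b) \emph{The modulus of continuity.} Two points of $K$ at distance less than $2^{-n-1}$ lie in intersecting cells of level $n$. So \eqref{eq:final} gives $|F(z)-F(w)|\lesssim\omega(|z-w|)$ for $z,w\in K$.

Let $z$ lie in a hole $W$, let $z^*$ be a nearest point of $\partial W$, and put $d=|z-z^*|$ and $\nu=(z-z^*)/d$. Since $W$ is convex, the function $b(\zeta)=\re\sqrt{(\zeta-z^*)\bar\nu}$ is harmonic in $W$ and satisfies $b(\zeta)\gtrsim|\zeta-z^*|^{1/2}$. On $\partial W$ we therefore have
\[
|F-F(z^*)|\lesssim\omega(\sqrt d)+d^{-1/4}b .
\]
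By the maximum principle this holds at $z$ as well, so $|F(z)-F(z^*)|\lesssim\omega(\sqrt d)+d^{1/4}\lesssim\omega(d)$.

Now let $z,w\in\C$ with $r=|z-w|$ small. If $\dist(z,K)\ge2\sqrt r$, then Cauchy's estimate for the bounded function $F-\mathrm{id}$ gives $|F(z)-F(w)|\lesssim\sqrt r$. Otherwise we pass through nearest points of $K$ and get $|F(z)-F(w)|\lesssim\omega(6\sqrt r)$. Both bounds are $\lesssim\omega(r)$, which is the required estimate.

(c) \emph{The area.} For each $V\ne V_0$ choose a child $V'$ that does not contain the apex of $V$; then $k(V')=1$. The convex set $U(V')$ contains two vertices of $T(V)$ and the image of the midpoint of a side of $W(V)$. By (B2), $|U(V')|\ge\eps_{j(V)}S(V)/2$. Using (B1) and $j(V')\le j(V)+1$, we get
\[
|\Omega(V)|\le16\,\eps_{j(V')}^2\,|U(V')| .
\]
A cell with $k=1$ has a larger rank than its grandparent. So a nested family of such cells with a common rank has at most two members. Cells that are not nested correspond to convex sets with disjoint interiors. Therefore
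\[
|V_0|-|F(K)|=\sum_V|\Omega(V)|\le\Big(2\eps_0^3+32\sum_{j\ge0}\eps_j^2\Big)|V_0| ,
\]
and this is at most $\delta|V_0|$ if $\eps_0$ is small enough. \qed

\end{document}
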